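\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,amsfonts}
\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\MA{Monge-Amp\`ere }
\DeclareMathOperator{\dist}{dist}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title[Optimal transport from Lipschitz domains]{Sharp regularity of optimal transport from Lipschitz domains to convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $n\ge2$, we prove that the optimal transport map from a bounded Lipschitz domain to a bounded convex domain is $C^{1/n}$ up to the boundary, and that its potential is globally $W^{2,p}$ for $p<\frac{n}{n-1}$, with a weak type bound at the endpoint. Both exponents are optimal. The tools are a two-point maximum principle for \MA equations with monotone right-hand side, and a truncation of the Hessian that preserves subsolutions.
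\end{abstract}

\maketitle

\section{Introduction}
Let $U_1$ and $U_2$ be bounded open sets in $\R^n$, $n\ge 2$, carrying densities $f$ and $g$ of equal mass, with
\begin{equation}\label{bounds}
0<\lambda\le f\le\Lambda \ \text{ on }\overline U_1,\qquad \lambda\le g\le\Lambda\ \text{ on }\overline U_2 .
\end{equation}
Among the maps $T$ that push $f\,dx$ forward to $g\,dy$, exactly one minimizes
$$\int_{U_1}|Tx-x|^2f(x)\,dx .$$
By Brenier's theorem \cite{B}, it is the gradient of a convex potential $\psi$.

Caffarelli \cite{C3} showed that $T$ can be discontinuous when the target $U_2$ is not convex. When $U_2$ is convex, he proved that $\psi$ is strictly convex in $U_1$ and is an Alexandrov solution of
\begin{equation}\label{MA}
\det D^2\psi=\frac{f}{g(\nabla\psi)}\,\chi_{U_1}\quad\text{in }\R^n .
\end{equation}
The interior theory of the \MA equation \cite{C1,C2,DF,DFS,Sc} then applies, whatever the shape of the source $U_1$.

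The theory up to the boundary, in contrast, was built for two convex domains. In that case $T$ is globally H\"older continuous \cite{C4}, and globally $C^{1,\alpha}$ if the boundaries and densities are regular enough \cite{C5,U,CLW1}. Savin and Yu \cite{SY1} discovered that no regularity of the boundaries is needed for Sobolev estimates: for planar convex domains and constant densities, $\psi\in W^{2,p}(U_1)$ for all finite $p$. They also obtained a global $W^{2,1+\eps}$-estimate for convex domains under \eqref{bounds} alone \cite{SY2}. Collins and Tong \cite{CT} extended the $W^{2,p}$-estimate to all dimensions by means of a monotonicity formula. See \cite{CLiW,CFT} for further developments.

Much less is known when the source is not convex. There are perturbative results \cite{CF,CLW2,MO}. Andriyanova and Chen \cite{AC} proved a global H\"older estimate, with a small exponent, when $U_1$ is a convex set with finitely many convex holes. In the plane, for constant densities and smooth uniformly convex holes, Mooney and Rakshit \cite{MR} reached the optimal regularity, namely $C^{1,1/2}$ and $W^{2,p}$ for $p<2$. Hu and Li \cite{HL} proved a $W^{2,1+\eps}$-estimate for another class of planar sources. For a general smooth source, to our knowledge, the optimal exponents were unknown even in the plane, and no global $W^{2,p}$-estimate with $p>1$ was available for $n\ge3$.

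Here we determine the optimal global regularity for all Lipschitz sources in all dimensions.

\begin{thm}\label{main}
Let $U_1\subset\R^n$ be a bounded Lipschitz domain and $U_2\subset \R^n$ a bounded convex domain. Let $f$ and $g$ be H\"older continuous and satisfy \eqref{bounds}. Then
$$|\nabla\psi(x)-\nabla\psi(x')|\le C|x-x'|^{1/n}\quad\text{for all }x,x'\in\overline U_1,$$
and
$$\big|\{x\in U_1:\ \|D^2\psi(x)\|>K\}\big|\le C K^{-\frac{n}{n-1}}\quad\text{for all }K>0 .$$
In particular, $\psi\in W^{2,p}(U_1)$ for every $p<\frac n{n-1}$. The constant $C$ depends only on $n$, $U_1$, the inner and outer radii of $U_2$, $\lambda$, $\Lambda$, and the H\"older exponents and norms of $f$ and $g$.
\end{thm}

Neither estimate can be improved, even for analytic domains and constant densities: both are attained by the transport from a spherical shell to a ball. Thus corners, edges and oscillations of a Lipschitz boundary cause no more loss than a round hole does. Outward cusps, on the other hand, can make both exponents arbitrarily bad. These examples are in Remarks \ref{shell} and \ref{cusp}.

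For rougher densities we obtain the following.

\begin{thm}\label{rough}
Let $U_1$ and $U_2$ be as in Theorem \ref{main}, and let $f,g$ be Borel functions satisfying \eqref{bounds}.
\begin{enumerate}
\item There are $\alpha_0,\eps>0$, depending only on $n$ and $\Lambda/\lambda$, such that
$$\psi\in C^{1,\alpha_0}(\overline U_1)\cap W^{2,1+\eps}(U_1).$$
\item If $f$ and $g$ are continuous on $\overline U_1$ and $\overline U_2$, then $\psi\in C^{1,\alpha}(\overline U_1)\cap W^{2,p}(U_1)$ for all $\alpha<\frac1n$ and $p<\frac n{n-1}$.
\end{enumerate}
The H\"older seminorm of $\nabla \psi$ and the Lebesgue norm of $D^2\psi$ are bounded in terms of $n$, $U_1$, the inner and outer radii of $U_2$, $\lambda$, $\Lambda$ and, in {\rm(2)}, the exponents and the moduli of continuity.
\end{thm}

The methods for convex domains rely on the doubling property of the \MA measure, which allows one to normalize sections at boundary points and to argue by compactness. For a non-convex source, $\chi_{U_1}$ is in general not doubling on thin convex sets. Moreover, $\psi$ need not be strictly convex on $\overline U_1$. For the shell it is constant on the whole inner sphere. Our proof therefore does not normalize sections.

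The property of a Lipschitz domain that we use is that $\chi_{U_1}$ is locally nondecreasing in a cone of directions. The main observation is that if $u>0$ is convex and $\det D^2u$ is nondecreasing in the direction $e$, then
$$\frac{(\partial_eu)_+^{\,n+1}}{u}$$
satisfies a maximum principle. When $u$ is the height of $\psi$ above a supporting plane, a bound for this quantity is a $C^{1,1/n}$-estimate along $e$. We prove a two-point version, in which the densities are not differentiated. It cannot be localized by an arbitrary cut-off, because for $n\ge3$ there are merely Lipschitz local solutions of $\det D^2u=1$ \cite{CY}. It does allow an affine cut-off. This bounds the H\"older constant at a point by its values at points where a fixed auxiliary function is larger by a definite amount, and finitely many such steps give the estimate.

To pass to the Hessian, we compare $\psi$ with the smallest function above it whose Hessian is at most $K$. The H\"older estimate makes this function essentially a subsolution of \eqref{MA} outside a boundary layer of width $K^{-n/(n-1)}$. Since its gradient stays in $\overline U_2$, a count of the total mass then bounds the set where $\|D^2\psi\|>2K$ by the volume of that layer.

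Several ingredients have well-known ancestors. Doubling of variables in H\"older estimates goes back to Ishii and Lions \cite{IL}, and maximum principles for finite differences of transport potentials were used by Caffarelli \cite{C6} and Kolesnikov \cite{K}. Our iteration is a quantitative form of Caffarelli's argument with extreme points \cite{C1}. The exponent $1/n$ occurs in Savin's work on the \MA obstacle problem \cite{S}. The truncation is the Lasry-Lions envelope \cite{LL}, its subsolution property is in the spirit of \cite{ALL}, and the count of mass is a real analogue of the Bedford-Taylor comparison principle \cite{BT}. The final covering argument for bounded densities is of the kind used in \cite{DF,DFS,Sc}.

Section 2 fixes notation, recalls the interior theory and gives the examples. Section 3 contains the two-point maximum principle and the resulting a priori H\"older estimate. The Hessian is estimated in Section 4, and Theorems \ref{main} and \ref{rough} are deduced in Section 5.

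\section{Potentials, cones and two examples}
By a Lipschitz domain we mean an open set which, near each boundary point, is the region above a Lipschitz graph in suitable orthonormal coordinates. It need not be connected. We extend $f$ by zero outside $U_1$. After translating the two domains, we assume that $0\in U_1$ and that a largest ball in $U_2$ is centred at $0$. We put $L=\max_{\overline U_2}|y|$.

For a convex function $w$, $D^2w$ denotes the pointwise Hessian, which exists almost everywhere, and $\|\cdot\|$ is the operator norm. Recall that $D^2w$ and $\det D^2w$ are the densities of the absolutely continuous parts of the distributional Hessian and of the \MA measure of $w$. In particular
\begin{equation}\label{area}
\int_{\R^n}\det D^2w\,dx\le|\partial w(\R^n)| .
\end{equation}

We use the following results of Brenier \cite{B}, Caffarelli \cite{C2,C3} and De Philippis and Figalli \cite{DF}. See also the book \cite{F}.

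\begin{prop}\label{known}
Let $U_1$ be a bounded Lipschitz domain and $U_2$ a bounded convex domain, and assume \eqref{bounds}. There is a convex function $\psi:\R^n\to\R$ with $\partial\psi(\R^n)\subset\overline U_2$ whose gradient pushes $f\,dx$ to $g\,dy$. It solves \eqref{MA} in the Alexandrov sense and belongs to $W^{2,1}_{loc}(U_1)$. If $f$ and $g$ are smooth in $U_1$ and $U_2$, then $\psi$ is smooth in $U_1$.
\end{prop}

The word \emph{potential} will always refer to this function on $\R^n$. It is $L$-Lipschitz. It is unique up to a constant, since its Legendre transform is $+\infty$ outside $\overline U_2$ and has the inverse transport map as its gradient in the connected set $U_2$. Almost every $y\in U_2$ is the slope of a supporting plane at a point of $U_1$, so
\begin{equation}\label{coercive}
\psi(x)\ge\psi(0)+c|x|-C,
\end{equation}
where $c$ is the inner radius of $U_2$ and $C=2L\operatorname{diam}U_1$.

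Next we formulate the monotonicity that a Lipschitz boundary provides. Let $\Gamma(\nu,\theta)$ be the set of unit vectors that make an angle at most $\theta$ with the unit vector $\nu$.

\begin{defi}\label{defmono}
Fix $r_0\in(0,1]$, $\theta_0>0$ and a nondecreasing function $\omega:(0,\infty)\to[0,\infty)$. A function $\rho\ge0$ is \emph{$\omega$-monotone near} $\bar x$ if there is a unit vector $\nu(\bar x)$ such that
\begin{equation}\label{mono}
\rho(x+se)\ge \exp(-\omega(s))\,\rho(x)
\end{equation}
whenever $e\in\Gamma(\nu(\bar x),\theta_0)$, $s>0$, and both $x$ and $x+se$ lie in $B_{r_0}(\bar x)$.
\end{defi}

Constant functions $\omega$ are allowed.

\begin{lem}\label{cone}
There are $r_0$ and $\theta_0$, depending only on $U_1$, with the following property. Suppose that $|\log f(x)-\log f(x')|\le\omega(|x-x'|)$ for distinct $x,x'\in U_1$. If $\eta\ge0$ is a mollifier supported in $B_{r_0}$ and $a\ge0$ is a constant, then $f*\eta+a$ is $\omega$-monotone near every point of $\R^n$.
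\end{lem}

\begin{proof}
Cover $\partial U_1$ by finitely many Lipschitz charts. If $r_0$ and $\theta_0$ are small, then for each $\bar x\in\R^n$ there is $\nu$ such that
$$x+se\in U_1\quad\text{for } x\in U_1\cap B_{2r_0}(\bar x),\quad e\in\Gamma(\nu,\theta_0),\quad 0<s\le2r_0 .$$
Indeed, any $\nu$ will do if $B_{4r_0}(\bar x)$ misses $\partial U_1$, and otherwise we take the vertical direction of a chart containing this ball. Hence $f$ satisfies \eqref{mono} for all $x\in B_{2r_0}(\bar x)$ and $s\le 2r_0$. Now average against $\eta$ and add $a$.
\end{proof}

We measure H\"older continuity of the gradient as follows.

\begin{defi}
Given $\alpha\in(0,1)$, set $\kappa=\frac1{1+\alpha}$. If a convex function $\psi:\R^n\to\R$ is differentiable at $x$, let
$$H(x)=\sup_{z\ne0}\frac{\psi(x+z)-\psi(x)-\nabla\psi(x)\cdot z}{|z|^{1+\alpha}} .$$
\end{defi}

\begin{lem}\label{glaeser}
Let $x,x'$ be points where $\psi$ is differentiable and $H$ is finite. If $u\ge0$ differs from $\psi$ by an affine function, then
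\begin{equation}\label{gl}
|\nabla u(x)|\le2H(x)^\kappa u(x)^{1-\kappa}.
\end{equation}
Moreover, $|\nabla\psi(x)-\nabla\psi(x')|\le2\max\{H(x),H(x')\}\,|x-x'|^\alpha$.
\end{lem}

\begin{proof}
Moving a distance $t$ from $x$ against the gradient gives
$$0\le u(x)-t|\nabla u(x)|+H(x)t^{1+\alpha}.$$
The choice $t=(u(x)/H(x))^\kappa$, or the corresponding limit if one of these numbers vanishes, yields \eqref{gl}. For the second claim, let $u$ be the height of $\psi$ above its tangent plane at $x'$, so that $u(x)\le H(x')|x-x'|^{1+\alpha}$, and note that $(1+\alpha)(1-\kappa)=\alpha$.
\end{proof}

\begin{rem}\label{shell}
The exponents in Theorem \ref{main} are optimal, by the standard radial example. Let $U_1=\{1<|x|<2^{1/n}\}$, $U_2=B_1$ and $f=g=1$. Then
$$\nabla\psi(x)=(|x|^n-1)^{1/n}\frac{x}{|x|}\quad\text{in }U_1.$$
This map is not $C^\alpha$ up to the boundary for any $\alpha>\frac1n$. The norm $\|D^2\psi\|$ is comparable to $(|x|-1)^{-\frac{n-1}n}$, so the set where it exceeds a large $K$ has measure comparable to $K^{-\frac n{n-1}}$. In particular $\psi\notin W^{2,\frac n{n-1}}(U_1)$.
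\end{rem}

\begin{rem}\label{cusp}
For sources with cusps there are no universal exponents. We use the holomorphic representation of planar solutions, see for instance \cite{RS}. For $m>1$ and $z$ in the sector $|\arg z|<\frac\pi{2m}$, put
$$x=(\operatorname{Re}z,\operatorname{Im}z^m),\qquad y=(\operatorname{Re}z^m,\operatorname{Im}z),\qquad mz^{m-1}=P+iQ .$$
Since $P>0$, the map $z\mapsto y$ is a diffeomorphism onto $\{y_1>0\}$, and
$$\frac{\partial y}{\partial x}=\frac1P\begin{pmatrix}P^2+Q^2&-Q\\-Q&1\end{pmatrix}$$
is symmetric and positive, with determinant $1$. So $y\mapsto x$ is the area preserving gradient of a strictly convex function. Let $U_2=B_1\cap\{y_1>0\}$, and let $U_1$ be its image, which near $0$ is a cusp $\{x_1>0,\ |x_2|<c_mx_1^m\}$. Comparing $z$ with $\bar z$ shows that the transport from $U_1$ to $U_2$ is no better than $C^{1/m}$. Also, $\int_{U_1}\psi_{22}^p\,dx$ is the integral of $P^{1-p}$ in the $z$-plane, which diverges for $p\ge1+\frac2{m-1}$.
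\end{rem}

\section{Growth along monotone directions}
This section is devoted to an a priori estimate for smooth solutions. Its constant does not involve any upper or lower bound for the right-hand side.

\begin{thm}\label{apriori}
Let $\psi:\R^n\to\R$ be convex and $L$-Lipschitz, with $\{\psi\le1\}\subset B_R$. Assume that $\psi\in C^2(B_{R+1})$, and that $\rho=\det D^2\psi$ is positive in $B_{R+1}$ and $\omega$-monotone near every point of $B_R$. Suppose that one of the following holds:
\begin{enumerate}
\item[(a)] $\omega$ is a constant $\omega_0$, and $\alpha>0$ is small, depending only on $n$ and $\omega_0$;
\item[(b)] $\omega(s)\to0$ as $s\to0$, and $0<\alpha<\frac1n$;
\item[(c)] $\omega(s)=C_0s^\gamma$ with $\gamma\in(0,1]$, and $\alpha=\frac1n$.
\end{enumerate}
Then
$$|\nabla\psi(x)-\nabla\psi(x')|\le C|x-x'|^\alpha\quad\text{for }x,x'\in\{\psi\le0\},$$
where $C$ depends only on $n,L,R,r_0,\theta_0,\omega$ and $\alpha$.
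\end{thm}

All constants in this section have the same dependence.

The following computation, which is not used below, shows where the exponent comes from. Let $u>0$ be smooth and convex, with $\det D^2u=\rho>0$ and $u_e>0$. At a critical point of $W=\log u_e-\theta\log u$, with $\theta>0$, we have
$$\frac{u_{ee}}{u_e^2}=\frac\theta u,\qquad \frac{u^{ij}u_iu_j}{u^2}=\frac1{\theta u},$$
and therefore
$$u^{ij}W_{ij}=\frac{\rho_e}{\rho\,u_e}+\frac{1-(n+1)\theta}{u}.$$
If $\rho_e\ge0$, this excludes interior maxima for $\theta<\frac1{n+1}$. With $\kappa=1-\theta$, an upper bound for $W$ says that
$$u(x+se)^\kappa\le u(x)^\kappa+Ms\quad\text{for }s\ge0 .$$

We will prove an inequality of this kind directly. To tolerate the error $\omega$, we replace the two powers by slightly different concave profiles. This forces the two points of a positive maximum to lie at separated heights, and the separation produces a definite gain.

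\begin{lem}\label{profiles}
In each of the cases {\rm(a)}, {\rm(b)}, {\rm(c)}, there are $h_0\in(0,1]$ and functions $\phi_1\le\phi_2$ in $C([0,h_0])\cap C^2((0,h_0])$ with
\begin{equation}\label{size}
\phi_i(0)=0,\qquad \phi_i''<0,\qquad C^{-1}h^{\kappa-1}\le\phi_i'(h)\le Ch^{\kappa-1},
\end{equation}
which have the following property. Set $J_i=-\phi_i''/(\phi_i')^{n+2}$. If $0<h_2<h_1\le h_0$ and
\begin{equation}\label{sep}
\phi_2(h_2)<\phi_1(h_1)+\phi_1'(h_1)(h_2-h_1),
\end{equation}
then
\begin{equation}\label{gain}
\log\frac{J_2(h_2)}{J_1(h_1)}>\omega(h_1^\kappa)+h_1^\kappa .
\end{equation}
\end{lem}

\begin{proof}
\textit{Cases {\rm(a)} and {\rm(b)}.} The function $a(q)=(1-\kappa)q^\kappa+\kappa q^{\kappa-1}$ is increasing on $[1,\infty)$, with $a(1)=1$ and $a'(1)=0$. For some $q>1$ take
$$\phi_1(h)=h^\kappa,\qquad\phi_2(h)=a(q)h^\kappa .$$
Then \eqref{sep} reads $a(q)<a(h_1/h_2)$, so $h_1/h_2>q$. With
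$$\beta=(n+1)\kappa-n=\frac{1-n\alpha}{1+\alpha}>0,$$
we get
$$\frac{J_2(h_2)}{J_1(h_1)}=a(q)^{-n-1}\Big(\frac{h_1}{h_2}\Big)^\beta\ge a(q)^{-n-1}q^\beta .$$
In case (b), the right side is larger than $1$ when $q$ is close to $1$. We fix such a $q$ and then take $h_0$ small. In case (a), let $\alpha\le\frac1{2n+1}$, $q=1/\alpha$ and $h_0=1$. Then $\beta\ge\frac12$ and $a(q)\le2$, so the right side is at least $2^{-n-1}\alpha^{-1/2}$. This exceeds $\exp(\omega_0+1)$ for small $\alpha$.

\textit{Case {\rm(c)}.} Now $\kappa=\frac n{n+1}$. Let $3\eps=\gamma\kappa$ and
$$G_1(h)=h-h^{1+\eps},\qquad G_2(h)=G_1(h)-h^{1+3\eps},\qquad\phi_i(h)=\int_0^hG_i(t)^{-\frac1{n+1}}dt .$$
Take $h_0$ so small that $\frac12\le G_i'\le1$ on $[0,h_0]$. Then \eqref{size} holds, $J_i=G_i'/(n+1)$, and, with constants independent of $h_0$,
$$\phi_2(h)-\phi_1(h)\ge ch^{\kappa+3\eps},\qquad|\phi_1''(h)|\le Ch^{\kappa-2}.$$
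Subtract $\phi_1(h_2)$ from both sides of \eqref{sep}. Taylor's formula gives
$$ch_2^{\kappa+3\eps}\le Ch_2^{\kappa-2}(h_1-h_2)^2 .$$
If $h_2\ge h_1/2$, it follows that $1-h_2/h_1\ge ch_1^{3\eps/2}$. This is also true if $h_2<h_1/2$. Since $h_1^\eps-h_2^\eps\ge\eps h_1^\eps(1-h_2/h_1)$, we find
$$G_2'(h_2)-G_1'(h_1)=(1+\eps)(h_1^\eps-h_2^\eps)-(1+3\eps)h_2^{3\eps}\ge ch_1^{5\eps/2}-2h_1^{3\eps}.$$
For small $h_0$ this is larger than $(C_0+1)h_1^{3\eps}\ge\omega(h_1^\kappa)+h_1^\kappa$. As $0<G_i'\le1$, the difference of the logarithms is at least as large, and \eqref{gain} follows.
\end{proof}

Let $\psi$ be as in Theorem \ref{apriori}. We order the points of $B_{R+1}$ by the function
$$\zeta(x)=\frac{|x|^2}{(R+1)^2}-\psi(x),$$
which is uniformly convex on any convex set where $\psi$ is affine. Put
$$N(t)=\sup\{H(x):\ x\in B_{R+1},\ \zeta(x)\ge t\},\qquad r=\frac{r_0}4,\qquad\sigma=\frac{r^2}{4(R+1)^2},$$
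with $\sup\emptyset=0$. The next proposition is the two-point maximum principle.

\begin{prop}\label{twopoint}
There are constants $s_0\in(0,r]$ and $C$ such that, if $\bar x\in B_R$, $e\in\Gamma(\nu(\bar x),\theta_0)$ and $|x_0-\bar x|\le r$, then for $0\le s\le s_0$
$$\psi(x_0+se)-\psi(x_0)-s\,\partial_e\psi(x_0)\le C\big(1+N(\zeta(x_0)+3\sigma)\big)s^{1+\alpha}.$$
\end{prop}

\begin{proof}
Write $N=N(\zeta(x_0)+3\sigma)$, which we may assume to be finite. For $0<\delta\le h_0\sigma/4$ define
\begin{align*}
u(x)&=\psi(x)-\psi(x_0)-\nabla\psi(x_0)\cdot(x-x_0)+\delta,\\
\ell(x)&=\nabla\zeta(x_0)\cdot(x-x_0)+\sigma,\\
D&=\{x\in\overline B_r(x_0):\ u(x)\le h_0\,\ell(x)\}.
\end{align*}
The set $D$ is compact and convex, contains $x_0$, and lies in $B_{r_0}(\bar x)\subset B_{R+1}$. Since $u\ge\delta$, we have $\ell>0$ on $D$. Also $\ell+|\nabla\ell|+|\nabla u|\le C$ on $D$. No constant below depends on $\delta$.

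On $D$ let $h=u/\ell\in(0,h_0]$ and $F_i=\ell\,\phi_i(h)$, with $\phi_i$ from Lemma \ref{profiles}. Differentiating, and using that $u=\ell h$ with $\ell$ affine, we obtain
\begin{align}
\nabla F_i&=\phi_i\nabla\ell+\ell\phi_i'\nabla h=\phi_i'\nabla u+(\phi_i-h\phi_i')\nabla\ell,\label{dF}\\
D^2F_i&=\phi_i'\,D^2\psi+\ell\phi_i''\,\nabla h\otimes\nabla h .\label{ddF}
\end{align}

\textit{Claim:} If $M=C_*(1+N)^\kappa$ with $C_*$ a large constant, then
\begin{equation}\label{claim}
Z(x,s):=F_1(x+se)-F_2(x)-Ms\le0\quad\text{whenever } s\ge0 \text{ and } x,\,x+se\in D .
\end{equation}

The claim implies the proposition. Indeed, if $s_0$ is small and $s\le s_0$, then at $x_0+se$ we have $\ell\ge\sigma/2$ and $u\le\delta+2Ls\le h_0\sigma/2$, so this point lies in $D$. By \eqref{size} and \eqref{claim},
$$c\,u(x_0+se)^\kappa\le F_1(x_0+se)\le C\delta^\kappa+Ms .$$
We let $\delta\to0$ and raise to the power $1/\kappa=1+\alpha$.

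Suppose the claim fails. Then $Z$ attains a positive maximum at some $(x_2,s)$, and $s>0$ because $F_1\le F_2$. Set $x_1=x_2+se$, $h_i=h(x_i)$ and $\ell_i=\ell(x_i)$.

\textit{Step 1: Both points are interior.} The segment $[x_2,x_1]$ lies in $D$, so we may move either endpoint toward the other. Maximality gives
\begin{equation}\label{oneside}
\partial_eF_1(x_1)\ge M,\qquad\partial_eF_2(x_2)\ge M .
\end{equation}
Where $h=h_0$, \eqref{dF} shows that $|\nabla F_i|\le C$. At a point $x\in D\cap\partial B_r(x_0)$ we have
$$\zeta(x)=\zeta(x_0)+\big(\ell(x)-\sigma\big)+4\sigma-\big(u(x)-\delta\big)\ge\zeta(x_0)+3\sigma,$$
since $u\le\ell$ on $D$. Hence $H(x)\le N$, and \eqref{dF}, \eqref{size} and \eqref{gl} give
$$|\nabla F_i(x)|\le C\Big(\frac\ell u\Big)^{1-\kappa}N^\kappa u^{1-\kappa}+C\le C(1+N)^\kappa .$$
For large $C_*$ both bounds are incompatible with \eqref{oneside}. So $x_1$ and $x_2$ are interior points of $D$, and
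\begin{equation}\label{first}
\partial_eF_1(x_1)=\partial_eF_2(x_2)=M .
\end{equation}

\textit{Step 2: The heights are separated.} Since $Z(x_2,s)>0$ and $|\ell_1-\ell_2|\le Cs$,
$$\ell_1\phi_1(h_1)>\ell_2\phi_1(h_2)+Ms\ge\ell_1\phi_1(h_2)+(M-C)s .$$
Thus $h_2<h_1$ if $C_*$ is large. Next, the convex function
$$w=\phi_1'(h_1)\,u+\big(\phi_1(h_1)-h_1\phi_1'(h_1)\big)\ell$$
has the same value and gradient as $F_1$ at $x_1$. By \eqref{first},
$$w(x_2)\ge F_1(x_1)-Ms>F_2(x_2).$$
Dividing by $\ell_2$ gives \eqref{sep}. Therefore \eqref{gain} holds.

\textit{Step 3: Comparison of the determinants.} For all $\xi\in\R^n$ and $\tau\in\R$, the function $t\mapsto Z(x_2+t\xi,s+t\tau)$ has a local maximum at $0$. Writing $A[\xi]=A\xi\cdot\xi$, we get $D^2F_1(x_1)[\xi+\tau e]\le D^2F_2(x_2)[\xi]$. Let
$$p_i=\big(-\ell_i\phi_i''(h_i)\big)^{1/2}\,\nabla h(x_i).$$
By \eqref{ddF} the inequality becomes
\begin{equation}\label{second}
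\phi_1'(h_1)D^2\psi(x_1)[\xi+\tau e]-\big(p_1\cdot(\xi+\tau e)\big)^2\le\phi_2'(h_2)D^2\psi(x_2)[\xi]-(p_2\cdot\xi)^2 .
\end{equation}
From \eqref{dF} and \eqref{first},
\begin{equation}\label{pe}
(p_i\cdot e)^2=\frac{-\phi_i''(h_i)}{\ell_i\,\phi_i'(h_i)^2}\big(M-\phi_i(h_i)\,\partial_e\ell\big)^2,
\end{equation}
which is not zero for large $C_*$. We choose $\tau$, depending linearly on $\xi$, so that the two squares in \eqref{second} cancel. That is, we take $\xi+\tau e=S\xi$, where
$$S\xi=\xi+\frac{(p_2-p_1)\cdot\xi}{p_1\cdot e}\,e,\qquad\det S=\frac{p_2\cdot e}{p_1\cdot e}.$$
Then
$$0\le\phi_1'(h_1)\,S^TD^2\psi(x_1)S\le\phi_2'(h_2)\,D^2\psi(x_2).$$
Taking determinants and inserting \eqref{pe}, we arrive at
\begin{equation}\label{ratio}
\frac{\rho(x_1)}{\rho(x_2)}\le\frac{J_1(h_1)}{J_2(h_2)}\cdot\frac{\ell_2}{\ell_1}\cdot\left(\frac{M-\phi_1(h_1)\,\partial_e\ell}{M-\phi_2(h_2)\,\partial_e\ell}\right)^2 .
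\end{equation}

Positivity of $Z$ gives $s\le\ell_1\phi_1(h_1)/M\le C\ell_1h_1^\kappa/M$, and hence $\ell_2/\ell_1\le1+Ch_1^\kappa/M$. Also $\phi_i(h_i)\le Ch_1^\kappa$ for $i=1,2$. So for large $C_*$ we have $s\le h_1^\kappa$, and the product of the last two factors in \eqref{ratio} is at most $\exp(h_1^\kappa)$. Together with \eqref{gain}, this yields
$$\log\frac{\rho(x_2+se)}{\rho(x_2)}<-\omega(h_1^\kappa)\le-\omega(s),$$
contrary to \eqref{mono}. The claim is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{apriori}]
We show that
\begin{equation}\label{step}
N(t)\le C\big(1+N(t+2\sigma)\big)\quad\text{for all }t\ge0 .
\end{equation}
Let $\bar x\in B_{R+1}$ with $\zeta(\bar x)\ge t\ge 0$. Then $\psi(\bar x)\le1$, so $\bar x\in B_R$. Since $|\nabla\zeta|\le L+2$ in $B_{R+1}$, we can fix $s_1\le s_0/2$ such that $\zeta\ge t-\sigma$ on $\overline B_{s_1}(\bar x)$.

Take $e\in\Gamma(\nu(\bar x),\theta_0)$ and $0<s\le s_1$, and let $x_0=\bar x-se$. By convexity, $\psi(\bar x)\ge\psi(x_0)+s\,\partial_e\psi(x_0)$. Proposition \ref{twopoint} therefore gives
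\begin{align*}
\psi(\bar x+se)+\psi(\bar x-se)-2\psi(\bar x)&\le\psi(x_0+2se)-\psi(x_0)-2s\,\partial_e\psi(x_0)\\
&\le C\big(1+N(t+2\sigma)\big)s^{1+\alpha}.
\end{align*}
The left side equals $\bar u(se)+\bar u(-se)$, where $\bar u(z)=\psi(\bar x+z)-\psi(\bar x)-\nabla\psi(\bar x)\cdot z$ is convex and nonnegative. The convex hull of the points $\pm se$, with $e\in\Gamma(\nu(\bar x),\theta_0)$, contains $\overline B_{cs}$ for some $c=c(\theta_0)>0$. It follows that
$$\bar u(z)\le C\big(1+N(t+2\sigma)\big)|z|^{1+\alpha}\quad\text{for }|z|\le cs_1 .$$
For larger $z$ the same bound follows from $\bar u(z)\le2L|z|$. This proves \eqref{step}.

Since $\psi>1$ on $\partial B_R$, we have $\zeta\le L(2R+1)$ in $B_{R+1}$, and $N(t)=0$ for larger $t$. A bounded number of applications of \eqref{step} gives $N(0)\le C$. The set $\{\psi\le0\}$ is contained in $B_R\cap\{\zeta\ge0\}$, so Lemma \ref{glaeser} completes the proof.
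\end{proof}

\section{Truncation of the Hessian}
We return to the potential $\psi$ of Proposition \ref{known}, and show how a H\"older estimate turns into integrability of the Hessian. Let $\rho$ be the right-hand side of \eqref{MA}, and put
$$d\mu=\rho\,dx,\qquad\Theta=\|D^2\psi\|,\qquad m(K)=\mu(\{\Theta>K\}).$$
Then $\det D^2\psi=\rho$ almost everywhere, $\lambda/\Lambda\le\rho\le\Lambda/\lambda$ in $U_1$, and the transport condition gives $\mu(\R^n)=|U_2|$.

For $K>0$ define
\begin{equation}\label{env}
v_K(x)=\sup\Big\{\sum_{i=0}^nt_i\Big(\psi(x+z_i)-\frac K2|z_i|^2\Big):\ t_i\ge0,\ \sum t_i=1,\ \sum t_iz_i=0\Big\},
\end{equation}
and let $E_K=\{v_K>\psi\}$.

\begin{lem}\label{envelope}
The function $v=v_K$ has the following properties.
\begin{enumerate}
\item $v\ge\psi$, both $v$ and $\frac K2|x|^2-v$ are convex, and $\partial v(\R^n)\subset\overline U_2$.
\item Each $x\in E_K$ is a convex combination of points $x_i$ at which $\psi$ is differentiable and
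$$\nabla\psi(x_i)-\nabla\psi(x_j)=K(x_i-x_j).$$
\item If $v$ is twice differentiable at $x\in E_K$, then $\|D^2v(x)\|=K$. If moreover $\rho\ge a$ in a neighborhood of the points $x_i$, then $\det D^2v(x)\ge a$.
\end{enumerate}
\end{lem}

\begin{proof}
As a supremum of convex functions, $v$ is convex. We have $\psi\le v\le\psi+\frac{L^2}{2K}$, so the Legendre transforms of $v$ and $\psi$ are finite on the same subset of $\overline U_2$. This gives $\partial v(\R^n)\subset\overline U_2$. By \eqref{env} and Carath\'eodory's theorem, $\frac K2|x|^2-v$ is the convex envelope $\hat Q$ of $Q=\frac K2|x|^2-\psi$. This proves (1).

Since $Q$ is continuous and superlinear, the supremum in \eqref{env} is attained. Fix $x\in E_K$ and a maximizer, discard the indices with $t_i=0$, and put $x_i=x+z_i$. These points are not all equal to $x$. If $l$ is an affine function supporting $\hat Q$ at $x$, then $l\le Q$ and $\sum t_il(x_i)=\sum t_iQ(x_i)$. Hence $l=Q$ at every $x_i$. In other words, the paraboloid $\frac K2|\cdot|^2-l$ touches $\psi$ from above at these points, which gives (2). Furthermore $\hat Q=l$ on their convex hull, which contains a segment centred at $x$. So $D^2\hat Q(x)$ has a zero eigenvalue when it exists, and $\|D^2v(x)\|=K$.

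Finally, $w=\sum t_i\big(\psi(\cdot+z_i)-\frac K2|z_i|^2\big)$ touches $v$ from below at $x$. The function $\det^{1/n}$ is concave and monotone on nonnegative matrices, so fine mollifications $w_k$ of $w$ satisfy $\det D^2w_k\ge a$ in a fixed neighborhood of $x$. Let $P$ be the second order Taylor polynomial of $v$ at $x$, and let $\eps>0$. Then $P+\eps|\cdot-x|^2-w$ has a strict local minimum at $x$, so $P+\eps|\cdot-x|^2-w_k$ has a local minimum near $x$ for large $k$. This gives $\det(D^2v(x)+2\eps I)\ge a$, and we let $\eps\to0$.
\end{proof}

Outside $E_K$ the function $v_K-\psi$ attains its minimum, and so
\begin{equation}\label{contact}
D^2\psi\le D^2v_K\le KI\quad\text{almost everywhere outside }E_K .
\end{equation}
At $\mu$-almost every point $D^2\psi$ is positive definite. There we denote by $\tau_1,\dots,\tau_n\ge0$ the eigenvalues of $(D^2\psi)^{-1}D^2v_K$. The next lemma is the count of mass mentioned in the introduction.

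\begin{lem}\label{mass}
For every $K>0$,
$$\int_{E_K}\sum_i\tau_i\,d\mu\le n\,\mu(E_K)\qquad\text{and}\qquad\mu(E_K)\le2\,m\Big(\frac K{2n}\Big).$$
\end{lem}

\begin{proof}
For $0<t<1$ the convex function $w_t=(1-t)\psi+tv_K$ has its subgradients in $\overline U_2$, because this set is convex. By \eqref{area}, $\int\det D^2w_t\,dx\le|U_2|=\mu(\R^n)$. By \eqref{contact}, $\det D^2w_t\ge\rho$ almost everywhere outside $E_K$. Hence
$$\mu(E_K)\ge\int_{E_K}\prod_i(1-t+t\tau_i)\,d\mu\ge(1-t)^n\mu(E_K)+t(1-t)^{n-1}\int_{E_K}\sum_i\tau_i\,d\mu .$$
Rearranging, dividing by $t$ and letting $t\to0$ gives the first inequality.

Almost everywhere in $E_K$ we have $\|D^2v_K\|=K$, so $\max_i\tau_i\ge K/\Theta$. Thus $\sum_i\tau_i\ge2n$ on $E_K\cap\{\Theta\le\frac K{2n}\}$. By the first inequality, this set carries at most half of $\mu(E_K)$.
\end{proof}

For the rest of this section we assume that, for some $\alpha\in(0,1)$,
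\begin{equation}\label{holder}
|\nabla\psi(x)-\nabla\psi(x')|\le C_1|x-x'|^\alpha\quad\text{for all $x,x'$ within distance $2$ of $U_1$.}
\end{equation}
Constants may now depend on $C_1$, $\alpha$ and the data listed in Theorem \ref{rough}. The only geometric fact we need is that, for $0<d\le1$, the layer
$$V_d=\{x\in U_1:\ \dist(x,\partial U_1)\le d\}$$
is covered by at most $Cd^{1-n}$ balls of radius $2d$ centred on $\partial U_1$.

\begin{prop}\label{weak}
Assume \eqref{holder}, and let $f$ and $g$ be continuous on $\overline U_1$ and $\overline U_2$. Then
$$m(K)\le CK^{-\frac1{1-\alpha}}\quad\text{for all }K>0 .$$
\end{prop}

\begin{proof}
Put $p=\frac1{1-\alpha}$ and $r_K=(C_1/K)^p$. Let $K\ge2L$ be so large that $2r_K\le1$, and set
$$V=V_{2r_K},\qquad\delta_K=\sup\big\{|\log\rho(x)-\log\rho(x')|:\ x,x'\in U_1,\ |x-x'|\le2r_K\big\}.$$
Then $\mu(V)\le CK^{-p}$. By \eqref{holder} and the continuity of the densities, $\delta_K\to0$ at a controlled rate as $K\to\infty$.

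Let $x\in E_K\cap U_1$, and let $x_i$ be the points of Lemma \ref{envelope}. They satisfy $|x_i-x_j|\le2L/K\le1$, so they lie within distance $1$ of $x$. Now \eqref{holder} gives $K|x_i-x_j|\le C_1|x_i-x_j|^\alpha$, and therefore $|x_i-x|\le r_K$. If $x\notin V$, then $\rho\ge\exp(-\delta_K)\rho(x)$ near the $x_i$. By Lemma \ref{envelope}(3),
$$\sum_i\log\tau_i\ge-\delta_K\quad\text{$\mu$-almost everywhere in }E_K\setminus V .$$
Combining this with the first inequality of Lemma \ref{mass}, we obtain
\begin{equation}\label{deficit}
\int_{E_K\setminus V}\sum_i(\tau_i-1-\log\tau_i)\,d\mu\le n\,\mu(V)+\delta_K\,\mu(E_K).
\end{equation}

Every term of the sum is nonnegative. By \eqref{contact}, almost every point of $U_1\cap\{\Theta>2K\}$ lies in $E_K$. At such a point some $\tau_i$ is less than $\frac12$, because $D^2v_K\le KI$, and the integrand is at least $\log2-\frac12>\frac16$. So \eqref{deficit} and the second inequality of Lemma \ref{mass} give
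$$m(2K)\le(6n+1)\mu(V)+6\delta_K\,\mu(E_K)\le CK^{-p}+12\,\delta_K\,m\Big(\frac K{2n}\Big).$$
Choose $K_0$ so that for $K\ge K_0$ this inequality holds and $12(4n)^p\delta_K\le\frac12$. Since $m\le|U_2|$, the quantity $A(t)=\sup_{K\le t}K^pm(K)$ is finite, and $A(t)\le C+\frac12A(t)$ for all $t$. Thus $A(t)\le2C$.
\end{proof}

For discontinuous densities $\delta_K$ is not small. We then use only the second inequality of Lemma \ref{mass}.

\begin{prop}\label{gehring}
Assume \eqref{holder}. There is $\eps>0$, depending only on $n$, $\Lambda/\lambda$ and $\alpha$, such that $\int_{U_1}\Theta^{1+\eps}dx\le C$.
\end{prop}

\begin{proof}
Testing the measure $\Delta\psi\ge\Theta\,dx$ against a cut-off function shows that, for every affine $l\le\psi$,
$$\frac1{|B_r|}\int_{B_r(x)}\Theta\le C(n)\,r^{-2}\sup_{B_{2r}(x)}(\psi-l).$$
At a point outside $E_K$, Lemma \ref{envelope}(1) provides a paraboloid with Hessian $KI$ that touches $\psi$ from above. Taking for $l$ the tangent plane at such a point, or the tangent plane at $x$, we get
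\begin{align}
\frac1{|B_r|}\int_{B_r(x)}\Theta&\le C_nK&&\text{if }B_r(x)\not\subset E_K,\label{av1}\\
\frac1{|B_r|}\int_{B_r(x)}\Theta&\le C_2\,r^{\alpha-1}&&\text{if }x\in\overline U_1,\ r\le1,\label{av2}
\end{align}
with $C_n$ dimensional. In particular $\int_{U_1}\Theta\le C$.

Let $d=(C_2/K)^{\frac1{1-\alpha}}$, and take $K\ge K_0\ge1$, with $K_0$ so large that $d\le\frac15$. By \eqref{av2},
$$\int_{V_d}\Theta\le Cd^\alpha\le CK^{-\alpha}.$$
Let $x\in U_1\setminus V_d$ be a Lebesgue point of $\Theta$ with $\Theta(x)>K$. Let $r\le1$ be the largest radius for which the average of $\Theta$ on $B_r(x)$ is at least $K$. By \eqref{av2}, $r\le d$. So $B_r(x)\subset U_1$, and the average on $B_{5r}(x)$ is less than $K$. By \eqref{av1}, $B_r(x)\subset E_{K/(2C_n)}$. Vitali's covering lemma now gives
$$\int_{(U_1\setminus V_d)\cap\{\Theta>K\}}\Theta\le5^nK\,|U_1\cap E_{K/(2C_n)}| .$$
By Lemma \ref{mass} we conclude that
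\begin{equation}\label{reverse}
\int_{U_1\cap\{\Theta>K\}}\Theta\le AK\,|U_1\cap\{\Theta>c_nK\}|+CK^{-\alpha}\quad\text{for }K\ge K_0,
\end{equation}
where $A=2\cdot5^n(\Lambda/\lambda)^2$ and $c_n\in(0,1)$ is dimensional.

Let $0<\eps\le\alpha/2$ and $I(t)=\int_{U_1}\Theta\min\{\Theta,t\}^\eps$, which is finite. Multiply the left side of \eqref{reverse} by $\eps K^{\eps-1}$ and integrate over $0<K<t$, using $\int_{U_1}\Theta\le C$ for $K<K_0$. The result is
$$I(t)\le C+\eps A\int_{U_1}\min\{\Theta/c_n,t\}^{1+\eps}\le C+\eps Ac_n^{-2}I(t).$$
We take $\eps\le c_n^2/(2A)$, absorb the last term, and let $t\to\infty$.
\end{proof}

\section{Proof of the main results}
It remains to apply Theorem \ref{apriori}. We do so on a large ball filled with a small positive density, where only interior regularity is needed.

\begin{proof}[Proof of Theorems \ref{main} and \ref{rough}]
\textit{Step 1: Approximation.} Choose $R_1$ so that $B_{R_1}$ contains all points within distance $2$ of $U_1$. By \eqref{coercive} and the Lipschitz bound, there are radii $R_2$ and $R_3$, depending only on the data, such that $R_{k+1}>R_k+1$ and
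\begin{equation}\label{radii}
\min_{\partial B_{R_{k+1}}}\psi\ge\max_{\overline B_{R_k+1}}\psi+2\qquad\text{for }k=1,2 .
\end{equation}
Extend $g$ to $\R^n$ by composing it with the nearest point projection onto $\overline U_2$. This keeps its bounds and its modulus of continuity. With $\eta_j$ a standard mollifier supported in $B_{1/j}$, define
$$f_j=c_j\Big(f*\eta_j+\frac1j\Big)\ \text{ on }B_{R_3+2},\qquad g_j=\exp\big((\log g)*\eta_j\big)\ \text{ on }\overline U_2,$$
where $c_j\to1$ makes the masses equal. Let $\psi_j$ be the potential of the transport from $f_j$ to $g_j$, with $\psi_j(0)=\psi(0)$. It is $L$-Lipschitz. By Proposition \ref{known} it is smooth in $B_{R_3+2}$, and there
$$\rho_j:=\det D^2\psi_j=\frac{f_j}{g_j(\nabla\psi_j)}>0 .$$

Every subsequence of $\psi_j$ has a further subsequence that converges locally uniformly, with gradients converging almost everywhere. The limit is convex and has subgradients in $\overline U_2$. Since $f_j\to f$ and $g_j\to g$ in $L^1$, its gradient pushes $f\,dx$ to $g\,dy$. By uniqueness of the potential, $\psi_j\to\psi$ locally uniformly in $\R^n$.

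It follows from \eqref{radii} and convexity that, for large $j$ and $k=1,2$, the function $\psi_{j,k}=\psi_j-\max_{\overline B_{R_k+1}}\psi_j$ satisfies
$$B_{R_k+1}\subset\{\psi_{j,k}\le0\}\subset\{\psi_{j,k}\le1\}\subset B_{R_{k+1}} .$$

\textit{Step 2: Bounded densities.} By Lemma \ref{cone} and \eqref{bounds}, for large $j$ the function $\rho_j$ is $\omega$-monotone near every point of $B_{R_3}$, with $\omega\equiv2\log(\Lambda/\lambda)$. Theorem \ref{apriori}(a), applied to $\psi_{j,2}$ with $R=R_3$, gives $\alpha_0=\alpha_0(n,\Lambda/\lambda)$ and a constant $C$ independent of $j$ such that
\begin{equation}\label{firstpass}
|\nabla\psi_j(x)-\nabla\psi_j(x')|\le C|x-x'|^{\alpha_0}\quad\text{in }B_{R_2+1}.
\end{equation}
In the limit, $\psi$ satisfies \eqref{holder} with exponent $\alpha_0$. Since $\psi\in W^{2,1}_{loc}(U_1)$, its distributional and pointwise Hessians agree in $U_1$. So Proposition \ref{gehring} completes the proof of Theorem \ref{rough}(1).

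\textit{Step 3: Continuous densities.} Let $\omega_f$ and $\omega_g$ be the moduli of continuity of $\log f$ on $\overline U_1$ and of $\log g$. By Lemma \ref{cone} and \eqref{firstpass}, $\rho_j$ is $\omega$-monotone near every point of $B_{R_2}$, with
\begin{equation}\label{modulus}
\omega(s)=\omega_f(s)+\omega_g(Cs^{\alpha_0}).
\end{equation}
We apply Theorem \ref{apriori}(b) to $\psi_{j,1}$ with $R=R_2$ and let $j\to\infty$. This gives \eqref{holder} for every $\alpha<\frac1n$. Given $p<\frac n{n-1}$, choose such an $\alpha$ with $\frac1{1-\alpha}>p$. Proposition \ref{weak} then bounds $\|D^2\psi\|_{L^p(U_1)}$, which proves Theorem \ref{rough}(2).

\textit{Step 4: H\"older densities.} Now the function in \eqref{modulus} is at most $C_0s^\gamma$ for $s\le2$, with some $\gamma\in(0,1]$. Larger $s$ do not occur in Definition \ref{defmono}. Hence Theorem \ref{apriori}(c) applies to $\psi_{j,1}$, and in the limit \eqref{holder} holds with $\alpha=\frac1n$. This is the first estimate of Theorem \ref{main}. Since $\frac1{1-\alpha}=\frac n{n-1}$ and $\rho\ge\lambda/\Lambda$ in $U_1$, the second one follows from Proposition \ref{weak}.
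\end{proof}

\end{document}
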